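\documentclass[twocolumn,prl]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\newcommand{\tZ}{\tilde Z}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Proof of hydrodynamic long-time tails after a quench\\ in noisy interacting quantum chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fluctuating hydrodynamics predicts that a diffusive chain relaxes as $t^{-1/2}$ after a homogeneous quench. Here we derive this law, including its amplitude, from the microscopic dynamics. We treat infinite chains with bounded occupation numbers, any finite-range Hamiltonian that conserves the particle number, and white noise of any nonzero strength in the potentials and hopping amplitudes. After a quench of arbitrary size, every local observable $O$ has the tail $\frac12\hat O''(\rho)(\chi_0-\chi)/\sqrt{8\pi Dt}$, with an absolute error that is $o(t^{-1/2})$ on time average. Here $\hat O(\rho)$ is the equilibrium value at density $\rho$, and $\chi_0$ and $\chi$ are the initial and thermal number variances per site. The proof uses no integrability, perturbation theory or hydrodynamic hypothesis.
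\end{abstract}
\maketitle

The densities of a few conserved quantities fix both the averages and the fluctuations of a thermal state. A system prepared with the right densities but the wrong fluctuations is therefore not yet in equilibrium. How it gets there is a basic question of many-body physics, and quantum gas microscopes can now follow the growth of number fluctuations in time \cite{Wienand}.

Hydrodynamics gives a simple answer. After a quench, fluctuations of a conserved density with wave number $q$ adjust at the rate $2Dq^2$, where $D$ is the diffusion constant. Lux, M\"uller, Mitra and Rosch \cite{Lux} concluded that even a translation-invariant chain relaxes only as $t^{-1/2}$, and that most observables inherit this tail. They tested the prediction in simulations of the Bose-Hubbard chain, with a fitted overall prefactor. In linear hydrodynamics this prefactor is set by the difference between the initial and the thermal variance of the conserved charge \cite{Matthies}. Nonlinear corrections are known for equilibrium correlators \cite{Mukerjee,Michailidis}. All these arguments postulate a stochastic diffusion equation. Exact numerical tests are restricted to small systems, and not all of them show the tail \cite{Maceira}.

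Two kinds of microscopic results are available. The first concerns solvable models. Duality bounds the relaxation of the symmetric exclusion process \cite{FGL}, and Essler and Penc recently obtained the $t^{-1/2}$ tail for free fermions with dephasing from the Bethe ansatz \cite{EsslerPenc}. In both cases the equations for correlation functions close. For interacting noisy chains they generally do not, and one relies on simulations and expansions \cite{Cai,Bernier,Asafov}. The second kind concerns classical models that are not solvable. Their sharp relaxation law is known when the initial configuration is drawn from equilibrium \cite{JLQY,GuYang}. This does not cover a quench, where the initial state has extensive relative entropy. Nonequilibrium fluctuation theorems \cite{ChangYau,LandimSethuraman} describe the smeared density, but not a local observable at order $t^{-1/2}$.

Below we prove the long-time tail for a general class of interacting quantum chains. Each site $x\in\mathbb Z$ holds $n_x=0,\dots,m$ bosons. The Hamiltonian $H$ is the sum of the translates of any local term that conserves the particle number. An example is the Bose-Hubbard model
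\begin{equation}\label{BH}
H=-J\sum_x k_x+\frac U2\sum_x n_x(n_x-1),
\end{equation}
with $k_x=a_x^\dagger a_{x+1}+a_{x+1}^\dagger a_x$ and the occupations cut off at $m$. We add independent white noise to every on-site potential and every hopping amplitude. Each noise realization gives a unitary evolution. On average, observables evolve with the generator
\begin{equation}\label{L}
\cL O=i[H,O]-\gamma\sum_x\big([n_x,[n_x,O]]+[k_x,[k_x,O]]\big).
\end{equation}

This setting has three useful features. (i) The interactions are arbitrary and $\gamma>0$ can be arbitrarily small, so the coherent dynamics is not a perturbation. (ii) No closed equation for the density is required, and $D$ may depend on the density. (iii) The equilibrium states are known. They are the product states $\nu_r\propto\prod_x z^{n_x}$, labeled by their density $r$. We write $\hat O(r)=\nu_r(O)$, and $\chi(r)$ for the variance of $n_x$ in $\nu_r$.

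The initial state can be any translation-invariant state, pure or mixed, with density $0<\rho<m$, in which $K_L=n_1+\dots+n_L$ obeys
\begin{equation}\label{init}
\begin{split}
\av{(K_L-\rho L)^2}_0&=\chi_0L+o(L),\\
\av{(K_L-\rho L)^4}_0&=o(L^3).
\end{split}
\end{equation}
This includes all product states and all exponentially clustering states, such as unique gapped ground states.

\emph{Theorem.} There is a constant $0<D<\infty$, which depends only on $\cL$ and $\rho$, such that every local observable satisfies
\begin{gather}
\av O_t=\hat O(\rho)+\frac{\hat O''(\rho)}{2}\,\frac{\chi_0-\chi}{\sqrt{8\pi Dt}}+\frac{\varepsilon_O(t)}{\sqrt t},\label{tail}\\
\lim_{T\to\infty}\frac1T\int_T^{2T}|\varepsilon_O(t)|\,dt=0,\label{err}
\end{gather}
where $\chi=\chi(\rho)$. Moreover, for every smooth $f$ of compact support,
\begin{multline}\label{profile}
\lim_{t\to\infty}\frac{1}{\sqrt t}\,{\rm Var}_t\sum_x f\Big(\frac{x}{\sqrt t}\Big)n_x=\chi\int f^2\\
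+(\chi_0-\chi)\iint f(y)f(y')\frac{e^{-(y-y')^2/8D}}{\sqrt{8\pi D}}\,dy\,dy'.
\end{multline}

The proof is given in the supplement, where Eq.~(\ref{Ddef}) expresses $D$ through equilibrium quantities. The thermodynamic limit is taken before $t\to\infty$. Since Eq.~(\ref{err}) controls the absolute error, $\varepsilon_O(t)\to0$ outside a set of times of density zero. To our knowledge, Eq.~(\ref{tail}) is the first proof of the quench tail for quantum chains that are not exactly solvable.

The initial state enters only through $\rho$ and $\chi_0$, and the dynamics only through $D$. The $t^{-1/2}$ tail is present exactly when $\chi_0\ne\chi$ and $\hat O''(\rho)\ne0$. Ratios of the tails of different observables are purely thermodynamic, as was argued in Ref.~\cite{Lux}.

Consider, for example, model (\ref{BH}) with $m=2$, the cutoff used for exact diagonalization in Ref.~\cite{Lux}, started from the Mott state $n_x=1$. Then $\chi_0=0$ and $\chi=2/3$. For the double occupancy $d_x=n_x(n_x-1)/2$, expanding $\nu_r$ gives $\hat d(1+y)=\frac13+\frac y2+\frac{y^2}8+\cO(y^3)$. In the sense of Eq.~(\ref{err}) we obtain
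\begin{equation}
\begin{split}
\av{d_x}_t-\frac13&\simeq-\frac{1}{12\sqrt{8\pi Dt}},\\
\av{d_xd_{x+1}}_t-\av{d_x}_t^2&\simeq-\frac{1}{6\sqrt{8\pi Dt}}
\end{split}
\end{equation}
for all $U$, $J$ and $\gamma>0$.

The proof is based on entropy production \cite{GPV} and has four steps. First, we write the current as a gradient plus a time derivative plus a small remainder. This adapts the nongradient method of Varadhan and Quastel \cite{Varadhan,Quastel,FUY,KL}, in its nonreversible form \cite{Komoriya}, to noncommuting observables. Second, a bootstrap shows that the relative entropy per site decays at least as fast as $t^{-1/2}$, with no logarithmic loss. Only an entropy of order one then remains per diffusion length. Third, we exclude rare regions. A macroscopic density deviation of width $\sqrt t$ and probability $t^{-1/2}$ is compatible with the entropy bound and would change the amplitude. We rule it out with a nonlinear function of the accumulated charge. Fourth, we replace local observables by functions of the coarse-grained density, following the second-order Boltzmann-Gibbs principle of Gon\c calves and Jara \cite{GJ}.

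Several questions remain open. The noise is essential to the proof, so the theorem does not cover the isolated chain, where energy is a second slow mode. We have not excluded exceptional times in Eq.~(\ref{tail}), and we do not determine the subleading power. In the presence of the noise in Eq.~(\ref{L}), however weak, the leading tail has no free parameter once $D$ is known. An experiment can read off $D$ from the width in Eq.~(\ref{profile}) and then test the amplitude of every local observable.

\clearpage
\onecolumngrid
\setcounter{equation}{0}
\setcounter{secnumdepth}{1}
\renewcommand{\theequation}{S\arabic{equation}}

\begin{center}
{\large\bf Supplementary Material to: Proof of hydrodynamic long-time tails\\ after a quench in noisy interacting quantum chains}
\end{center}

This supplement contains the proof of Eqs.~(\ref{tail})--(\ref{profile}). We first collect the equilibrium input, relate entropy production to local equilibrium, and decompose the current. We then bound the entropy, exclude rare regions, and compute the density correlations and the tail of a general observable.

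\section{Notation and equilibrium estimates}

An operator is \emph{neutral} if it commutes with the total particle number, and $\cA$ is the real space of local, neutral, Hermitian operators. The shift is $\tau$, with $\tau n_x=n_{x+1}$. We write $B\circ B'=(BB'+B'B)/2$, $\bar B_L=L^{-1}\sum_{x=1}^L\tau^xB$ and $\bar n_L=K_L/L$.

The letter $V$ always denotes one of the operators $n_x,k_x$. With $\partial_VB=i[V,B]$ we have $\cL=i[H,\cdot\,]+\gamma\sum_V\partial_V^2$. The $V$ supported in an interval $\Lambda$, written $V\subset\Lambda$, generate all neutral operators on $\Lambda$. Indeed, the $n_x$ generate the projectors on Fock states, and hops connect all Fock states of equal particle number. An operator on $\Lambda$ that commutes with these $V$ is therefore a function of the particle number.

The symbol $\cO$ refers to the operator norm $\|\cdot\|$, and $\|B\|_t=\av{B^\dagger B}_t^{1/2}$. Constants $C_0$ depend only on $\cL$ and the initial state. Constants $C,c>0$ may also depend on the local operators involved, and hence on the accuracy $\epsilon$ of Sec.~\ref{sec:current}. Lengths are rounded to integers.

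Dynamical estimates are made on a ring of $N$ sites. We restrict the initial state to $N$ sites, average over the translations of the ring, and admix $\nu_\rho$ with weight $1/N$ to make the density matrix strictly positive. By the Lieb-Robinson bound \cite{NVZ}, local expectation values converge to those of the infinite chain as $N\to\infty$, uniformly on bounded time intervals. We take $N$ much larger than all other scales and divisible by every block length used. No constant depends on $N$.

The functions $\hat O$ are smooth on $[0,m]$, and $\chi(r)$ vanishes linearly at both ends. Let $\sigma_{L,K}$ be the normalized trace on the states of $L$ sites with $K$ particles. We use three known facts about these classical ensembles.

(E1) \emph{Logarithmic Sobolev inequality} \cite{Yau}. Any probability distribution $p$ on the configurations of $L$ sites with $K$ particles has relative entropy
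\[
S(p\|\sigma_{L,K})\le C_0L^2\sum\big[\sqrt{p(n)}-\sqrt{p(n')}\big]^2,
\]
where the sum runs over pairs related by a nearest-neighbor hop. This implies the Poincar\'e inequality with constant $C_0L^2$.

(E2) \emph{Local limit theorem} (Ref.~\cite{KL}, Appendix 2). In $\nu_r$, each value $K$ of $K_L$ has probability at most $C_0[1+L\chi(r)]^{-1/2}$. For $r=K/L$ the probability is at least $C_0^{-1}[1+L\chi(r)]^{-1/2}$. Hence the marginal of $\sigma_{L,K}$ on at most $3L/4$ sites is bounded by $C_0\nu_{K/L}$.

(E3) \emph{Equivalence of ensembles} \cite{KL,LPV}. For local $O$ and $r=K/L$ one has $\sigma_{L,K}(O)=\hat O(r)+\cO(1/L)$, uniformly in $K$. The Edgeworth expansion refines this to $\sigma_{L,K}(O)=\hat O(r)-\chi(r)\hat O''(r)/2L+o(1/L)$, uniformly for $r$ in compact subsets of $(0,m)$.

For $B\in\cA$ and real $|c_x|\le1$ we call
\begin{equation}\label{W}
W=\frac1L\sum_xc_x\big[\tau^xB-\hat B(\bar n_L)\big]
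\end{equation}
a \emph{block fluctuation}. The sum includes the translates supported in $[1,L]$. It obeys
\begin{equation}\label{conc}
\|W\|\le C,\qquad|\sigma_{L,K}(W)|\le C/L,\qquad\sigma_{L,K}\big(e^{cLW^2}\big)\le C.
\end{equation}
The second bound is (E3). For the third, split $W$ in the sector $K$ into a bounded number of sums $W_i$, each made of terms with disjoint supports that cover at most $3L/4$ sites. In $\nu_{K/L}$ these terms are independent, bounded and centered. Hoeffding's inequality and (E2) give the bound for each $W_i$. It extends to $W$ because $W^2\le C\sum_iW_i^2$ and $B\mapsto{\rm tr}\,e^B$ is monotone and convex.

\section{Entropy production and local equilibrium}

Let $\Gamma$ be the density matrix at time $t$, with eigenvalues $\mu_a$. The relative entropy per site is $s(t)=S(\Gamma\|\nu_\rho)/N\le C_0$, and the entropy production is $I=-ds/dt$. Since $\ln\nu_\rho$ is conserved,
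\begin{equation}\label{prod}
I=\gamma(I_{n_0}+I_{k_0}),\qquad
I_V(\Gamma)=\sum_{ab}|V_{ab}|^2(\mu_a-\mu_b)\ln\frac{\mu_a}{\mu_b}\ge4\big\|[V,\Gamma^{1/2}]\big\|_{\rm HS}^2 .
\end{equation}
Writing $[V,\Gamma]=[V,\Gamma^{1/2}]\Gamma^{1/2}+\Gamma^{1/2}[V,\Gamma^{1/2}]$ gives, for every Hermitian $B$,
\begin{equation}\label{basic}
|\av{\partial_VB}_t|\le C_0\sqrt I\,\|B\|_t .
\end{equation}

\emph{Coherences.} Let $\cE_x$ be complete dephasing at site $x$. The channel $P_v=\exp(v\partial_{n_x}^2)$ is a Gaussian average of phase rotations at $x$. The function $I_V(\Gamma)=\lim_{\alpha\to0}2\alpha^{-2}S(\Gamma\|e^{i\alpha V}\Gamma e^{-i\alpha V})$ is convex and invariant under the rotations generated by $V$. Hence $I_{n_x}(P_v\Gamma)\le I_{n_x}(\Gamma)$. A Gaussian wrapped on the circle is bounded below, so $P_1$ is a mixture of $\cE_x$, with some weight $c$, and other averages of rotations. By convexity,
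\[
c\,S(\Gamma\|\cE_x\Gamma)\le S(\Gamma\|\cE_x\Gamma)-S(P_1\Gamma\|\cE_x\Gamma)=\int_0^1I_{n_x}(P_v\Gamma)\,dv\le I/\gamma .
\]
We now dephase the sites of a set $\Lambda$ one after another. Monotonicity of the relative entropy gives
\begin{equation}\label{coh}
S(\Gamma'\|\cE_\Lambda\Gamma')\le C_0|\Lambda|I .
\end{equation}
Here $\Gamma'$ is either $\Gamma$ or the result of a nonselective measurement of any function of the occupations in $\Gamma$.

\emph{Blocks.} Measure $K=K_L$ and all occupations outside $[1,L]$. Call the outcome $\eta$, the average over outcomes $\mathbb E$, and the conditional state of the block $\Gamma_\eta$. Then
\begin{equation}\label{SL}
S_L:=\mathbb E\,S(\Gamma_\eta\|\sigma_{L,K})\le C_0L^3I .
\end{equation}
The coherences of $\Gamma_\eta$ contribute at most $C_0LI$, by Eq.~(\ref{coh}). For the diagonal part we use (E1). Let $p$ be the diagonal of $\Gamma$, and let the unitary $\Pi$ exchange two configurations of one bond that are related by a hop. Since $\sqrt{p(n)}$ is the length of the vector $\Gamma^{1/2}|n\rangle$,
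\[
\sum_n\big[\sqrt{p(\Pi n)}-\sqrt{p(n)}\big]^2\le\big\|[\Pi,\Gamma^{1/2}]\big\|_{\rm HS}^2\le C_0I .
\]
The last step holds because $\Pi$ is a polynomial in the $V$ of that bond. Summing over bonds proves Eq.~(\ref{SL}).

By superadditivity, the reduced state of the block has relative entropy at most $Ls$ with respect to $\nu_\rho$. If only $K$ is measured, the analog of $S_L$ is therefore at most $Ls$. For a block fluctuation it follows that
\begin{gather}
\av{W^2}_t\le C\big[L^{-1}+\min(s,L^2I)\big],\qquad
\av{W^4}_t\le C\big[L^{-2}+\min(s,L^2I)\big],\label{mom}\\
\mathbb E\,\Gamma_\eta(W)^2\le C(L^{-2}+L^2I).\label{cond}
\end{gather}
To see this, use the variational inequality $\Gamma_\eta(B)\le S(\Gamma_\eta\|\sigma)+\ln\sigma(e^B)$ with $B=cLW^2$, $B=cLW^4$ and $B=\alpha\sqrt L[W-\sigma(W)]$. By Eq.~(\ref{conc}) the logarithm is at most $C$, $C/L$ and $C\alpha^2$, respectively. In the last case, optimize over $\alpha$ for each $\eta$. The same argument with $\nu_\rho$ in place of $\sigma$ gives, for $B\in\cA$,
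\begin{equation}\label{gc}
\Big\|\frac1L\sum_{x=1}^Lc_x[\tau^xB-\hat B(\rho)]\Big\|_t^2\le C(L^{-1}+s).
\end{equation}

\emph{A bound on the entropy.} Conversely, the density fluctuations control $s$:
\begin{equation}\label{ent}
s\le C_0\big[\av{(\bar n_L-\rho)^2}_t+L^{-1}+L^2I\big].
\end{equation}
Divide the ring into $N/L$ blocks with particle numbers $\mathbf K=(K^{(i)})$. With $\mathsf H$ the Shannon entropy, the chain rule reads
\[
Ns=S(\Gamma\|p)+\mathbb E\,S\big(p(\cdot|\mathbf K)\,\big\|\,{\textstyle\bigotimes_i}\sigma_{L,K^{(i)}}\big)-\sum_i\mathbb E\ln\nu_\rho(K^{(i)})-\mathsf H(\mathbf K).
\]
The first term is at most $C_0NI$. By tensorization of the relative entropy, the second is at most $(N/L)S_L$. Tilting $\nu_\rho$ to $\nu_{K/L}$ and using (E2) gives
\[
-\ln\nu_\rho(K_L=K)\le C_0L(K/L-\rho)^2+\tfrac12\ln L+C_0 .
\]
It remains to cancel the logarithm. Let $\eta_i$ be the measurement outcome for the union of blocks $i$ and $i+1$. It determines all partial sums of $\mathbf K$ except the $i$th. The chain rule for the partial sums thus gives $\mathsf H(\mathbf K)\ge\sum_{i<N/L}\mathsf H(K^{(i)}|\eta_i)$. By (E2), each value of $K^{(i)}$ has canonical probability at most $C_0[1+L\chi(\bar n_{2L})]^{-1/2}$ in the double block. Therefore
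\[
\mathsf H(K^{(i)}|\eta_i)\ge\tfrac12\av{\ln[1+L\chi(\bar n_{2L})]}_t-C_0-S_{2L}
\ge\tfrac12\ln L-C_0-C_0L\av{(\bar n_{2L}-\rho)^2}_t-S_{2L}.
\]
The second step uses that $\chi$ is bounded below near $\rho$, and $\ln L\le L$ elsewhere. The variance of $\bar n_{2L}$ is at most that of $\bar n_L$, and the one unmatched block is negligible for large $N$. This proves Eq.~(\ref{ent}).

\section{Diffusion constant and decomposition of the current}\label{sec:current}

\emph{Divergence form.} On neutral operators $\nu_r$ is a trace. Hence $\partial_V$ is bounded and antisymmetric for the scalar product $\nu_r(BB')$ on $\cA$. Let $h$ be the local term of $H$, supported in an interval $\Lambda$, and let $\Delta=\sum_{V\subset\Lambda}\partial_V^2$. The antisymmetric map $i[h,\cdot\,]$ annihilates the kernel of $\Delta$. With $\Delta^{-1}$ the pseudoinverse, it follows that
\[
i[h,\cdot\,]=\sum_{V,V'\subset\Lambda}\partial_V\mathsf b_{VV'}\partial_{V'},\qquad
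\mathsf b_{VV'}=\partial_V\Delta^{-1}i[h,\cdot\,]\Delta^{-1}\partial_{V'}=-\mathsf b_{V'V}^* .
\]
Summing over translates gives $\cL=\sum_{V,V'}\partial_V\sa_{VV'}\partial_{V'}$. The matrix $\sa$ is translation covariant, has finite range, is bounded uniformly in $r$, and has symmetric part $\gamma$. The current $j=\cL\sum_{x>0}n_x$ is thus a finite sum of terms $\partial_VB$ with $B\in\cA$.

A \emph{local form} is a pair $X=(X_{n_0},X_{k_0})$ of elements of $\cA$, extended to all $V$ by $X_{\tau V}=\tau X_V$. We define
\[
(X,Y)_r=\sum_{V=n_0,k_0}\nu_r(X_VY_V),\qquad\dv X=\sum_{V=n_0,k_0}\partial_VX_V,
\]
\[
(\grad g)_V=\partial_V\sum_x\tau^xg,\qquad e_V=\partial_V\sum_xx\,n_x,
\]
and $|X|_r^2=(X,X)_r$. A finite family $(Y_V)$ in $\cA$ can be \emph{folded} into a local form by shifting each member to $n_0$ or $k_0$ and adding. The divergence of the result differs from $\sum_V\partial_VY_V$ by a term $v-\tau v$ with $\hat v\equiv0$. In particular, up to such a term,
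\begin{equation}\label{fold}
j-\cL g=\dv\sa(e-\grad g),\qquad g\in\cA .
\end{equation}

Let $\cS$ be the space of local forms $Y$ with $\dv Y=u-\tau u$ for some $u\in\cA$. We call $\hat u'$ the \emph{slope} of $Y$. Summation by parts and $\sum_x{\rm Cov}_r(n_x,u)=\chi\hat u'$ give
\begin{equation}\label{slope}
(\grad g,Y)_r=0,\qquad(e,Y)_r=\chi(r)\hat u'(r)\qquad(Y\in\cS).
\end{equation}
For any function $w$, the difference $w(n_0)-w(n_1)$ is orthogonal to all functions of $n_0+n_1$. It therefore equals $(\partial_{n_0}^2+\partial_{k_0}^2)B$ for some neutral $B$ on the bond, and $Y^w=(\partial_{n_0}B,\partial_{k_0}B)$ lies in $\cS$. For $w(n)=n$ we call this form $Y^0$. It has slope $1$ and vanishes on an empty or full bond, so $|Y^0|_r^2\le C_0\chi(r)$.

\emph{The diffusion constant.} For $0<r<m$, complete the local forms to a Hilbert space and let $\cG_r$ be the closure of $\grad\cA$. By the Lax-Milgram lemma there is a unique $\xi_r\in e+\cG_r$ with $\sa\xi_r\perp\cG_r$. We define
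\begin{equation}\label{Ddef}
D(r)=\gamma|\xi_r|_r^2/\chi(r),\qquad D=D(\rho).
\end{equation}
This is the analog of the corrector formula for classical lattice gases \cite{KL}. Since $\chi=(\xi_r,Y^0)_r\le C_0\sqrt\chi\,|\xi_r|_r$, there is a constant $0<c_0<1/2$ with $D(r)>2c_0$ for all $r$.

\emph{Decomposition.} We claim that for every $\epsilon>0$ there are $u,g\in\cA$ and a local form $X$ such that
\begin{gather}
j-\cL g=u-\tau u+\dv X,\qquad\sup_r|X|_r\le\epsilon,\qquad\inf_r\hat u'(r)\ge c_0,\qquad\hat u(\rho)=0,\label{dec}\\
\gamma|\xi|_\rho^2-(\xi,X)_\rho=\chi\hat u'(\rho),\qquad|\hat u'(\rho)-D|\le C_0\epsilon,\qquad\text{where }\xi=e-\grad g.\label{einstein}
\end{gather}

We first show that $\cS$ is dense in $\cG_r^\perp$ for fixed $0<r<m$. This is Varadhan's closed-form argument \cite{Varadhan,KL}. Let $\zeta\perp\cS$. We must show that $\zeta\in\cG_r$. Denote by $E_\Lambda$ the average with $\nu_r$ over the sites outside $\Lambda=[-2L,2L]$. Any family on $\Lambda$ with $\sum_{V\subset\Lambda}\partial_VY_V=0$ folds into an element of $\cS$, so $\sum_V\nu_r(\zeta_VY_V)=0$. By finite-dimensional duality there is a neutral $\Psi$ on $\Lambda$, orthogonal to the functions of the particle number, with $\partial_V\Psi=E_\Lambda\zeta_V$ for all $V\subset\Lambda$. It obeys
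\[
\nu_r(\Psi^2)\le C_0L^2\sum_{V\subset\Lambda}\nu_r\big((\partial_V\Psi)^2\big)\le C_0L^3|\zeta|_r^2 .
\]
Here the off-diagonal part of $\Psi$ is controlled by the $\partial_{n_x}\Psi$. The diagonal part is controlled by the Poincar\'e inequality, because its change under a hop $\Pi$ is bounded in norm by $[\Pi,\Psi]$.

Set $\Psi_{ab}=E_{[-a,b]}\Psi$ and $g_L=L^{-2}\sum_{L<a,b\le2L}\Psi_{ab}/(a+b)$. In $\grad g_L$, the terms with $V\subset[-a,b]$ are averages of conditional expectations of $\zeta$ over growing intervals. They converge to $\zeta$. The bond at the right end contributes $(0,\partial_{k_0}P_L)$, with
\[
P_L=L^{-2}\sum_{a,b}\tau^{-b}(\Psi_{ab}-\Psi_{a,b-1})/(a+b).
\]
The increments in $b$ are orthogonal, so their norms sum to at most $[L\nu_r(\Psi^2)]^{1/2}$. Hence $\nu_r(P_L^2)$ is bounded. For $V\subset(-\infty,-1]$, the norm of $\partial_VP_L$ is at most $|\zeta|_r/L$. A weak limit of $P_L$ is therefore supported on $(-\infty,0]$ and commutes with all permutations of the negative sites. Expansion in an orthonormal product basis shows that it acts only on site $0$. Being neutral, it is a function $w_+(n_0)$. The left end likewise gives a function $w_-(n_1)$.

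After subtracting $\grad w_-(n_0)$ we find that $\zeta+(0,\partial_{k_0}w(n_0))\in\cG_r$, with $w=w_+-w_-$. Both $\zeta$ and $\cG_r$ are orthogonal to $Y^w$. Thus $\nu_r\big(w(n_0)[w(n_0)-w(n_1)]\big)=0$, so $w$ is constant and $\zeta\in\cG_r$.

It follows that for each $0<r<m$ there are $g\in\cA$ and $Y\in\cS$ with $|\sa(e-\grad g)-Y|_r<\epsilon/2$ and slope larger than $2c_0$. Both inequalities persist in a neighborhood of $r$. Near $r=0$ and $r=m$ they hold with $g=0$ and $Y=Y^0$.

To combine these choices, consider $r$-dependent forms with the norm $\sup_r|\cdot|_r$. For elements of $\cS$ we also record the slope, and add its supremum norm. Let $B=\tau^R\bar n_R$. As $R\to\infty$, $\grad(gB)\to r\grad g$. By the Weierstrass theorem, the closure of $\grad\cA$ is stable under multiplication by continuous functions of $r$. For $Y\in\cS$, normalize $\hat u(0)=0$ and write
\[
uB-\tau(uB)=(\dv Y)B+(\tau u)\frac1R\sum_{x=R+1}^{2R}\tau^x\dv Y^0 .
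\]
Folding gives elements of $\cS$ with slope $r\hat u'+\hat u$. By the law of large numbers they converge to $rY+\hat u(r)Y^0$. The continuous map $Y\mapsto rY+\hat uY^0$ therefore preserves the closure of $\cS$. Iterating it on $Y^0$ produces all polynomial multiples of $Y^0$, and hence all continuous ones. So the closure of $\cS$ is also stable under multiplication by $r$, and by continuous functions.

A partition of unity on $[0,m]$ now gives a single $g$ and a single $Y\in\cS$ with slope at least $c_0$, such that $X=\sa\xi-Y$ has norm at most $\epsilon$ for all $r$. With Eq.~(\ref{fold}) and a constant shift of $u$ this is Eq.~(\ref{dec}). By Eq.~(\ref{slope}), $\chi\hat u'(\rho)=(\xi,Y)_\rho=(\xi_\rho,Y)_\rho$. The first expression gives the identity in Eq.~(\ref{einstein}). The second gives the inequality, because $\gamma|\xi-\xi_\rho|_\rho^2=(\xi-\xi_\rho,X)_\rho$ implies $|\xi-\xi_\rho|_\rho\le\epsilon/\gamma$.

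\emph{The remainder out of equilibrium.} So far $X$ is small only in equilibrium. We also need that there are $q,v\in\cA$ with
\begin{equation}\label{HB}
X_{n_0}^2+X_{k_0}^2\le2\epsilon^2+\cL q+v-\tau v .
\end{equation}
If this failed, the Hahn-Banach theorem would give a gauge-invariant state $\omega$ that vanishes on all $\cL q+v-\tau v$ and has $\omega(X_{n_0}^2+X_{k_0}^2)\ge2\epsilon^2$. This state is translation invariant. It is stationary, since by the Lieb-Robinson bound local operators form a core for $\cL$. Use $\omega$ as the initial state in Eq.~(\ref{basic}) and let $N\to\infty$. As $\int_0^\infty I\,dt\le C_0$, we get $\omega(\partial_VB)=0$ for all $V$ and all local $B$. On every interval $\omega$ is then a mixture of the $\sigma_{L,K}$. By (E3), $\omega(X_{n_0}^2+X_{k_0}^2)\le\epsilon^2$, a contradiction.

\section{Dynamics of slow variables}

Fix a large time $T=\ell^2$ and consider $t\le T$. Let $A=1+\sup_{t\le T}\sqrt t\,s(t)$, which we do not yet know to be bounded. Then
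\begin{equation}\label{ints}
\int_0^Ts\,dt\le2A\ell,\qquad\int_0^T\min(s,L^2I)\,dt\le3AL,\qquad\int_0^t\sqrt I\,dt'\le C_0\sqrt A\,t^{1/4}.
\end{equation}
For the second bound, split the integral at $t=L^2$. For the third, use the Cauchy-Schwarz inequality on dyadic intervals.

A \emph{slow variable on the scale $L$} is an operator $Z=\sum_xf_x(n_x-\rho)$, where $f$ is real and finitely supported, and $\varphi_x=f_{x+1}-f_x$ obeys
\[
\sum_x|\varphi_x|\le C_0,\qquad\sum_x|\varphi_{x+1}-\varphi_x|\le C_0/L .
\]
It satisfies $\cL Z=\sum_x\varphi_x\tau^xj$.

\emph{A first bound on number fluctuations.} For all $R$ and $t\le T$,
\begin{equation}\label{crude}
\|K_R-\rho R\|_t^2\le C_0(R+A\ell).
\end{equation}
Take $f=1$ on $[1,R]$ and let it fall linearly to zero over $L=\lceil\sqrt t\,\rceil$ sites on each side. By Eq.~(\ref{init}), $\|Z\|_0^2\le C_0(R+L)$. We have $\cL Z^2=2Z\circ\cL Z+2\gamma\sum_V(\partial_VZ)^2$. Since $j$ is a sum of terms $\partial_VB$, the Leibniz rule and Eq.~(\ref{basic}) give
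\[
\frac{d}{dt'}\|Z\|_{t'}^2\le C_0\sqrt I\,(1+\|Z\|_{t'})+C_0/L .
\]
With Eq.~(\ref{ints}) this yields $\|Z\|_t^2\le C_0(R+AL)$. By Eq.~(\ref{gc}), the two edge regions have squared norm at most $C_0AL$. This proves Eq.~(\ref{crude}). Summation by parts extends it to every slow variable:
\begin{equation}\label{crude2}
\|Z\|_t\le C_0\sum_x|\varphi_x|\,(|x|+A\ell)^{1/2}.
\end{equation}

\emph{Corrected variables.} Let $\tZ=Z-\sum_x\varphi_x\tau^xg$, so that $\|\tZ-Z\|\le C$. Write $\varphi_V=\varphi_x$ for $V=n_x,k_x$. By Eq.~(\ref{dec}),
\begin{equation}\label{LZ}
\cL\tZ=\sum_x\varphi_x\tau^x(u-\tau u)+\sum_V\varphi_V\partial_VX_V .
\end{equation}
We apply two functions $F$ to $\tZ$, each with an operator $\kappa$ such that $\kappa^2=F''(\tZ)$:
\[
F_0(z)=z^2,\quad\kappa=\sqrt2;\qquad\qquad
F_1(z)=z^2-4\ell^2\sin^2\frac{z}{2\ell},\quad\kappa=2\sin\frac{\tZ}{2\ell}.
\]
Both obey $F'^2\le8F$, and $F_1(z)$ is comparable to $\min(z^2,z^4/\ell^2)$. Put $\Phi=F'(\tZ)$ and $\Theta=\tau^{-1}\tZ-\tZ$.

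Commuting a local neutral operator near $x$ with $\tZ$ gives another such operator and a factor $Cb_x$ in norm. Here $b_x\le C_0/L$ is the maximum of $|\varphi|$ in a fixed neighborhood of $x$, and $\sum_xb_x\le C$. This leads to the chain rules
\begin{gather}
\cL F(\tZ)=\Phi\circ\cL\tZ+\gamma\sum_V\kappa(\partial_V\tZ)^2\kappa+\cO(\ell^{-1}L^{-2}),\nonumber\\
\partial_V\Phi=\kappa(\partial_V\tZ)\kappa+\cO(b_x^2/\ell),\qquad
\tau^{-1}\Phi-\Phi=\kappa\Theta\kappa+\cO(1/\ell).\label{chain}
\end{gather}
They are exact for $F_0$. For $F_1$ it suffices to treat $\ell^2E$ with $E=e^{i\tZ/\ell}$. Let $\partial$ be $i$ times the commutator with a $V$, or with a term of $H$, near $x$. Duhamel's formula reads $\partial E=(i/\ell)\int_0^1e^{i\alpha\tZ/\ell}(\partial\tZ)e^{i(1-\alpha)\tZ/\ell}d\alpha$. Applying it once or twice and using the trapezoidal rule gives
\[
\partial E=\frac i\ell E\circ\partial\tZ+\cO(b_x^3/\ell^3),\qquad
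\partial^2E=\frac i\ell E\circ\partial^2\tZ-\frac1{\ell^2}E\circ(\partial\tZ)^2+\cO(b_x^3/\ell^3).
\]
Moving $\kappa$ past a local neutral operator costs a factor $Cb_x/\ell$. This proves the first two rules. The third follows from Duhamel's formula and $\|\Theta\|+\|[\tZ,\Theta]\|\le C$.

Equations (\ref{LZ}) and (\ref{chain}) combine to
\begin{gather}
\frac{d}{dt}\av{F(\tZ)}_t=\sum_x\varphi_x\av{\Phi\circ\tau^x(u-\tau u)}_t+\av{\kappa\,\Xi\,\kappa}_t+\cR+\cO(\ell^{-1}L^{-2}),\label{ev}\\
\Xi=\sum_V\big[\gamma(\partial_V\tZ)^2-\varphi_V(\partial_V\tZ)\circ X_V\big]=\cO(1/L),\qquad
\cR=\sum_V\varphi_V\av{\partial_V(\Phi\circ X_V)}_t .\nonumber
\end{gather}

\emph{The remainder.} Let $M=\sup_{t\le T}\av{F(\tZ)}_t$. As $L,\ell\to\infty$ at fixed $\epsilon$,
\begin{equation}\label{rem}
\int_0^T|\cR|\,dt\le[C_0\epsilon+o(1)](A\ell+M).
\end{equation}
By Eq.~(\ref{basic}) and $\|[\Phi,X_V]\|\le C$, we have $\cR^2\le C_0I\big[\sum_V|\varphi_V|\av{\Phi X_V^2\Phi}_t+C\big]$. For large $L$, Eq.~(\ref{HB}) gives
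\[
\sum_V|\varphi_V|X_V^2\le C_0\epsilon^2+\cL Q,\qquad Q=\sum_x|\varphi_x|\tau^xq .
\]
The quantities $\|Q\|$, $\|\cL\Phi\|$ and $\sum_V\|\partial_V\Phi\|$ are at most $C$. Hence $\av{\Phi(\cL Q)\Phi}_t$ differs from $\frac d{dt}\av{\Phi Q\Phi}_t$ by at most $C(1+\sqrt M)$, and $|\av{\Phi Q\Phi}_t|\le CM$. For $t$ larger than some $t_0(\epsilon)$ it follows that
\[
\int_{t/2}^t\sum_V|\varphi_V|\av{\Phi X_V^2\Phi}_{t'}\,dt'\le t\,(C_0\epsilon^2M+C).
\]
Since $\int_{t/2}^tI\,dt'\le C_0A/\sqrt t$, we get $\int_{t/2}^t|\cR|\,dt'\le\sqrt A\,t^{1/4}(C_0\epsilon\sqrt M+C)$. The times below $t_0$ contribute at most $C(1+\sqrt M)$. Summing over dyadic intervals proves Eq.~(\ref{rem}).

\section{Decay of the entropy and absence of rare regions}

Let $\beta_L$ be the uniform probability distribution on $\{1,\dots,L\}$. We choose $\varphi=\beta_L-\beta_R*\beta_R$, where $R=\ell/\delta$ with $0<\delta<1$, and $L\le\ell$ tends to infinity with $\ell$. With $\check n=R^{-1}\sum_{y=1}^R\tau^y\bar n_R$ we have
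\begin{equation}\label{shift}
\tau^{-1}Z-Z=\bar n_L-\check n,\qquad\|\check n-\rho\|_t^2\le C_0\delta A/\ell,
\end{equation}
where the bound comes from Eq.~(\ref{crude}). The gradient term in Eq.~(\ref{ev}) splits as
\[
\sum_x\varphi_x\tau^x(u-\tau u)=(1-\tau)\bar u_L-R^{-1}(\tau-\tau^{R+1})\bar u_R .
\]
By Eqs.~(\ref{gc}) and (\ref{ints}), the second part contributes at most $C\delta\sqrt{MA\ell}$ to the time integral. For the first part, translation invariance and Eq.~(\ref{chain}) give
\[
\av{\Phi\circ(1-\tau)\bar u_L}_t=-\av{\kappa(\Theta\circ\bar u_L)\kappa}_t+\cO\big(\ell^{-1}\|\bar u_L\|_t+\ell^{-1}L^{-1}\big).
\]
The error integrates to $o(1)A\ell$. Now $\Theta=\bar n_L-\check n+\cO(1/L)$ and $\bar u_L=\hat u(\bar n_L)+W+\cO(1/L)$, where $W$ is a block fluctuation. From $(r-\rho)\hat u(r)\ge c_0(r-\rho)^2$ we obtain the operator inequality
\[
\Theta\circ\bar u_L\ge\tfrac12c_0(\bar n_L-\rho)^2-C\big[W^2+(\check n-\rho)^2+L^{-1}\big].
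\]
The term with $\check n$ is controlled by Eq.~(\ref{shift}), since $\|\kappa\|\le2$ and $\|[\kappa,\check n]\|\le C/\ell L$. We integrate Eq.~(\ref{ev}) and use Eq.~(\ref{rem}). If first $\epsilon$ and then $\delta$ are small, the terms proportional to $M$ can be moved to the left side. The result is
\begin{equation}\label{energy}
M+\int_0^T\av{\kappa(\bar n_L-\rho)^2\kappa}_t\,dt\le C_0\av{F(\tZ)}_0+C\int_0^T\av{\kappa(W^2+L^{-1})\kappa}_t\,dt+[C_0\epsilon+C\delta+o(1)]A\ell .
\end{equation}

\emph{Entropy.} Take $F=F_0$ and $L=\delta\ell$. By Eqs.~(\ref{init}), (\ref{mom}) and (\ref{ints}), the right side of Eq.~(\ref{energy}) is at most $C\ell/\delta+[C_0\epsilon+C\delta+o(1)]A\ell$. Integrate Eq.~(\ref{ent}) over $[T/2,T]$ and use that $s$ decreases. This gives
\[
\sqrt T\,s(T)\le C/\delta+[C_0\epsilon+C\delta+o(1)]A .
\]
Fix $\epsilon$ and then $\delta$ so that the bracket is below $1/2$ for all large $T$. Since $A$ is nondecreasing in $T$, taking the supremum over times shows that $A$ is bounded:
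\begin{equation}\label{sdecay}
s(t)\le C_0/\sqrt t .
\end{equation}
From now on $A\le C_0$, and $\epsilon$ and $\delta$ are free again.

\emph{Rare regions.} We next show that for every fixed $\theta>0$,
\begin{equation}\label{rare}
\sup_{t\le\ell^2}\av{(\bar n_{\theta\ell}-\rho)^4}_t=o(1/\ell).
\end{equation}
Take $F=F_1$ and $L=\ell^{2/3}$, with $\epsilon$ and $\delta$ fixed. By Eq.~(\ref{crude2}), $\|\tZ\|_t=\cO(\ell^{1/2})$, so $\|\kappa\|_t=\cO(\ell^{-1/2})$. Replacing $\tZ$ by $Z$ changes both $\tZ$ and $\ell\kappa$ by bounded operators. It therefore changes $\av{F_1(\tZ)}_t$ only by $\cO(\ell^{1/2})$. Summation by parts and the second condition in Eq.~(\ref{init}) give $\av{F_1(Z)}_0\le\av{Z^4}_0/\ell^2=o(\ell)$. Furthermore,
\[
\av{\kappa W^2\kappa}_t\le\|\kappa\|_t\big(2\av{W^4}_t^{1/2}+C/\ell L\big),\qquad
\int_0^T\av{W^4}_t\,dt\le C(T/L^2+L)=\cO(\ell^{2/3}).
\]
The integral on the right of Eq.~(\ref{energy}) is thus $\cO(\ell^{5/6})$, and
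\[
\sup_{t\le T}\av{F_1(Z)}_t\le[C_0\epsilon+C\delta+o(1)]\ell .
\]
With $a=\theta\ell$, summing translates of Eq.~(\ref{shift}) gives an identity between diagonal operators,
\[
\tau^{-a}\bar n_a-\rho=\frac{\tau^{-a}Z-Z}{a}+\frac1a\sum_{y=0}^{a-1}\tau^{-y}(\check n-\rho)+\cO(L/a).
\]
The first term on the right is bounded by $m$. Its fourth power is therefore at most $C_\theta[F_1(Z)+F_1(\tau^{-a}Z)]/\ell^2$, where $C_\theta$ depends only on $\theta$ and $m$. The fourth moments of the other two terms are at most $C_0\delta/\ell$ and $\cO(\ell^{-4/3})$. Taking $\ell\to\infty$, then $\delta\to0$, then $\epsilon\to0$ proves Eq.~(\ref{rare}).

\section{Density correlations}

For smooth $f$ of compact support, $Z_f=\sum_xf(x/\ell)(n_x-\rho)$ is a slow variable on the scale $\ell$. Constants may now depend on $f$. For $0\le\lambda\le1$ define $c^\ell_\lambda(f_1,f_2)=\ell^{-1}\av{Z_{f_1}Z_{f_2}}_{\lambda\ell^2}$. We claim that, uniformly in $\lambda$,
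\begin{equation}\label{lin}
c^\ell_\lambda(f,f)=\chi_0\int f^2+2D\int_0^\lambda\Big[c^\ell_{\lambda'}(f,f'')+\chi\int f'^2\Big]d\lambda'+o(1).
\end{equation}
At $\lambda=0$ this follows from Eq.~(\ref{init}) and the identity $\av{Z_f^2}_0=-\frac12\sum_{x,y}\varphi_x\varphi_y{\rm Var}_0K_{|x-y|}$.

For $\lambda>0$ we use Eq.~(\ref{ev}) with $F=F_0$ and $Z=Z_f$. By Eqs.~(\ref{crude2}) and (\ref{rem}), $\cR$ contributes at most $C_0\epsilon+o(1)$. Next, $\partial_V\tZ=\varphi_V\xi_V+\cO(\ell^{-2})$. By Eq.~(\ref{sdecay}) and Pinsker's inequality, local expectation values tend to those of $\nu_\rho$. With Eq.~(\ref{einstein}) this gives $\ell\av\Xi_{\lambda\ell^2}\to\chi\hat u'(\rho)\int f'^2$. After a summation by parts, the gradient term in Eq.~(\ref{ev}) is
\[
\frac2\ell\big[\hat u'(\rho)c^\ell_\lambda(f,f'')+\av{\tZ\circ\Omega}_t+o(1)\big],\qquad
\Omega=\frac1\ell\sum_xf''(x/\ell)\,\tau^xw,\qquad w=u-\hat u'(\rho)(n_0-\rho).
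\]
Since $\epsilon$ is arbitrary, Eq.~(\ref{lin}) follows once we show that $\int_0^1|\av{\tZ\circ\Omega}_{\lambda\ell^2}|\,d\lambda\to0$.

By Eq.~(\ref{gc}), $\|\Omega\|_t\le C\ell^{-1/2}\lambda^{-1/4}$. We may therefore replace $\tZ$ by $Z$ and restrict to $\lambda\ge\lambda_0$ for any fixed $\lambda_0>0$. On this range, $\int\ell^3I\,d\lambda$ is bounded by Eq.~(\ref{sdecay}). Cover the support of $f(\cdot/\ell)$ with $\cO(1/\theta)$ blocks of length $L=\theta\ell$. Since $|\hat w(r)|\le C(r-\rho)^2$, each block contributes
\[
C\theta\big[W+\phi(\bar n_L)+\cO(1/L)\big]
\]
to $\Omega$, where $W$ is a block fluctuation and $|\phi(r)|\le C(r-\rho)^2$. By Eq.~(\ref{rare}), $\|Z\|_t\|\phi(\bar n_L)\|_t\to0$.

For the term $W$, write $Z=Z_1+Z_2$, where $Z_1$ is obtained by replacing $f$ by its mean on the block. Then $Z_1$ is a function of the measurement outcome $\eta$ for this block, and $Z_2$ is $C\theta L$ times a block fluctuation. Equations (\ref{mom}), (\ref{cond}) and (\ref{crude2}) give
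\[
|\av{Z_1W}_t|\le C\sqrt\ell\,(L^{-1}+L\sqrt I),\qquad|\av{Z_2\circ W}_t|\le C\theta(1+L^3I).
\]
Both integrate over $\lambda\in[\lambda_0,1]$ to $\cO(\theta)+o(1)$. Letting $\theta\to0$ proves Eq.~(\ref{lin}).

By Eq.~(\ref{crude2}), the forms $c^\ell_\lambda$ are uniformly bounded by Schwartz seminorms. By Eq.~(\ref{lin}) they are asymptotically equicontinuous in $\lambda$. Every subsequential limit $c_\lambda$ therefore solves Eq.~(\ref{lin}) without error term for all Schwartz functions. For $f_{\lambda'}=e^{D(\lambda-\lambda')\partial_y^2}f$ this equation gives
\[
\frac{d}{d\lambda'}c_{\lambda'}(f_{\lambda'},f_{\lambda'})=2D\chi\int(\partial_yf_{\lambda'})^2=\chi\frac{d}{d\lambda'}\int f_{\lambda'}^2 .
\]
The limit is thus unique, and uniformly in $\lambda$
\begin{equation}\label{sol}
c^\ell_\lambda(f,f)\to\chi\int f^2+(\chi_0-\chi)\int\big(e^{D\lambda\partial_y^2}f\big)^2 .
\end{equation}
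For $\lambda=1$ this is Eq.~(\ref{profile}).

For $\lambda\ge1/8$, Eq.~(\ref{sol}) extends to the indicator function of $[0,\theta]$. Indeed, by Eq.~(\ref{gc}), smoothing its edges over a width $\theta'$ changes $\|Z_f\|_t$ by at most $C_0\sqrt{\theta'\ell}$. With $L=\theta\ell$ we obtain, uniformly for $\ell^2/8\le t\le\ell^2$,
\begin{equation}\label{blockvar}
\av{(\bar n_L-\rho)^2}_t-\frac\chi L=\frac{\chi_0-\chi}{\sqrt{8\pi Dt}}+\frac{\cO(\theta^2)+o(1)}{\ell}.
\end{equation}

\section{Long-time tail of a local observable}

Let $O$ be local and Hermitian. Its part that is off-diagonal in the Fock basis is a finite sum of terms $\partial_{n_x}B$. By Eq.~(\ref{basic}) this part contributes at most $C\sqrt I$, and it does not contribute to $\hat O$. We may therefore take $O$ diagonal and supported in $[1,L_0]$, with $L_0$ a power of two. Define $O_L=\sigma_{L,K_L}(O)$, a function of $K_L$. Pinsker's inequality and Eq.~(\ref{SL}) give $|\av{O-O_{L_0}}_t|\le C\sqrt I$.

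We now double the block repeatedly, as in Ref.~\cite{GJ}. The operator $w_L=\frac12(O_L+\tau^LO_L)-O_{2L}$ has zero mean in every $\sigma_{2L,K}$. By (E3) and Taylor's theorem,
\[
|w_L|\le C(\bar n_L-\tau^L\bar n_L)^2+C/L .
\]
The difference of the two densities is twice a block fluctuation of the double block. Equation (\ref{conc}) thus gives $\ln\sigma_{2L,K}(e^{\alpha Lw_L})\le C\alpha^2$ for $|\alpha|\le c$. The variational inequality with $|\alpha|=\min(c,\sqrt{S_{2L}})$ yields $L|\av{w_L}_t|\le C(\sqrt{S_{2L}}+S_{2L})$. By translation invariance, $\av{w_L}_t=\av{O_L-O_{2L}}_t$. Summing over powers of two and using Eq.~(\ref{SL}), we find
\begin{equation}\label{BG}
|\av{O-O_L}_t|\le C\big(\sqrt{LI}+L^2I\big).
\end{equation}

Let $\ell$ and $L=\theta\ell$ be powers of two with $\theta<1$, and let $\ell^2/8\le t\le\ell^2$. By Eq.~(\ref{sdecay}), the time average of $I$ on this interval is at most $C_0\ell^{-3}$. The time average of Eq.~(\ref{BG}) is therefore at most $C\sqrt\theta/\ell$.

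It remains to evaluate $\av{O_L}_t$. We have $\av{\bar n_L}_t=\rho$. Equations (\ref{crude}) and (\ref{rare}) and the Cauchy-Schwarz inequality give $\av{|\bar n_L-\rho|^3}_t=o(1/\ell)$. Expanding (E3) around $\rho$ then yields
\begin{equation}
\av{O_L}_t=\hat O(\rho)+\frac{\hat O''(\rho)}2\Big[\av{(\bar n_L-\rho)^2}_t-\frac\chi L\Big]+o(1/\ell).
\end{equation}
The bracket is given by Eq.~(\ref{blockvar}). Hence the average of $|\varepsilon_O(t)|$ over $[\ell^2/8,\ell^2]$ is at most $C\sqrt\theta+o(1)$. This bound is uniform in large $N$, so it holds for the infinite chain. Every interval $[T,2T]$ lies in such a window, and $\theta$ is arbitrarily small. This proves Eqs.~(\ref{tail}) and (\ref{err}).

\end{document}
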